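# Square-root discrepancy for arithmetic progressions of unbounded length, and the Steinitz constant of $\ell_p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős asked how slowly $h(d)$ can grow if one colouring $f:\mathbb N\to\{\pm1\}$ has discrepancy at most $h(d)$ on every finite arithmetic progression of difference $d$. Using the splitting argument of Karingula and Lovett, we show that $\sum_d h(d)^{-2}\le c_0$ suffices. This lowers Beck's exponent $8$ to the optimal exponent $1/2$. For monotone $h$, convergence of this series is exactly the threshold for the existence of exponentially many such colourings. We also show that the Steinitz constant of $\ell_p^d$ is $\Theta_p(\sqrt d)$ for $2<p<\infty$, and lower the bound for $\ell_\infty^d$ from $O(d)$ to $O(\sqrt{d\log d})$.

## 1. Results

### Erdős's problem

Let $h:\mathbb N\to(0,\infty)$. Call a $\pm1$ colouring $f$ of $\mathbb N$, or of $[N]$, *$h$-balanced* if
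$$\Big|\sum_{n\in P}f(n)\Big|\le h(d)$$
for every $d$ and every finite arithmetic progression $P$ of difference $d$ in its domain. Let $Z_N(h)$ be the number of $h$-balanced colourings of $[N]$.

Erdős [Er] asked for the smallest $h$ that admits a balanced colouring of $\mathbb N$. This is Problem 177 in Bloom's list of Erdős problems. The following was known.

- Cantor, Erdős, Schreiber and Straus obtained $h(d)=O(d!)$.
- Beck [Be] obtained $h(d)=O_\eta(d^{8+\eta})$ for every $\eta>0$. This is the best upper bound we know of.
- For differences $d\le D$ only, Beck and Spencer [BS] obtained $\sqrt d\,(\log D)^{O(1)}$, with a colouring that depends on $D$.
- Roth's theorem [Ro] forces $\max_{d\le D}h(d)=\Omega(\sqrt D)$.

**Theorem 1.** There is an absolute constant $c_0>0$ such that the following hold.

(a) If $\sum_d h(d)^{-2}\le c_0$, then $\mathbb N$ has an $h$-balanced colouring. Moreover $Z_N(h)\ge e^{c_0N}$ for all large $N$.

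(b) If $h$ is nondecreasing and $\sum_d h(d)^{-2}=\infty$, then $Z_N(h)\le e^{o(N)}$.

In particular, for every $\eta>0$ one can take
$$h(d)=C_\eta\sqrt d\,(\log 2d)^{1/2+\eta}.$$
So the exponent in Erdős's problem is $1/2$.

### Steinitz constants

Let $S_p(d)$ be the least $S$ such that every finite zero-sum family in the unit ball of $\ell_p^d$ can be ordered with all partial sums of norm at most $S$.

Grinberg and Sevast'yanov [GS] proved $S_p(d)\le d$. OpenAI [OA] recently proved $S_2(d)=\Theta(\sqrt d)$. Comparing norms then gives $S_p(d)=O(d^{1-1/p})$ for $p\ge2$. For $p=\infty$ the conjectured order is $\sqrt d$, and the best bound depending only on $d$ was $O(d)$; see [BN, §1.4]. For families of $n\ge d$ vectors, Banaszczyk [Ba] gives $O(\sqrt{d\log n})$.

**Theorem 2.** For each $2<p<\infty$ we have $S_p(d)=\Theta_p(\sqrt d)$. Moreover $S_\infty(d)=O(\sqrt{d\log 2d})$.

Two logarithmic gaps remain. We do not decide whether a subexponential family of colourings achieves $h(d)=O(\sqrt d)$, and we do not remove the factor $\sqrt{\log d}$ for $p=\infty$.

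### Method and credit

Karingula and Lovett [KL], simplifying Guo, Fang and Lu [GFL], obtain signs from a distribution that is nearly invariant under given shifts. They split the distribution, record a bit, and preserve the mean of that bit.

We run their argument with feedback, so that the signs are the output of a causal linear filter. Signing with adaptive shifts, and the clipping used below, appear in a Dirichlet-energy form in [OA]. Fisher information is used as a criterion for signability in [AS].

For Theorem 1 we add two ingredients. The first is a column-by-column version of the Lovett–Meka entropy condition [LM]. The second is a filter that vanishes at the relevant roots of unity. The dyadic decomposition of progressions is in the spirit of [MS].

Theorem 2 uses the method through the Euclidean theorem of [OA]. The new part is a multiscale reduction in which frequent vectors cancel errors made by rare ones.

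## 2. Splitting with feedback

Write $\Delta(P,u)$ for the total variation distance between a distribution $P$ and its translate by $u$. Write $\mu(P)$ for the mean of $P$.

**Lemma 3.** Let $P$ be a finitely supported distribution on $\mathbb R^n\times\mathbb R^k$ with $\Delta(P,6e_j)\le1/6$ for $j\le n$. Let $m_j:\mathbb R^{j-1}\to[-\frac12,\frac12]$ be arbitrary functions. Then some $x\in\mathbb R^n$ satisfies
$$x_j-m_j(x_1,\dots,x_{j-1})\in\{\pm1\}\quad(j\le n),\qquad \mu(P)+(x,0)\in\operatorname{conv}\operatorname{supp}P.$$

*Proof.* We induct on $n$, for all $k$ at once. The case $n=0$ is trivial. Following [KL], define
$$P'(y,0)=\tfrac12\max_\pm P(y\pm3e_n),\qquad P'(y,1)=\tfrac12\min_\pm P(y\pm3e_n).$$
This is a distribution with mean $(\mu(P),\beta)$, where $\beta=\frac12(1-\Delta(P,6e_n))\ge5/12$.

The operation $P\mapsto P'$ is monotone, preserves mass and commutes with translations. Applying it to the pointwise minimum of $P$ and a translate of $P$ gives $\Delta(P',6e_j)\le\Delta(P,6e_j)$.

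Induction gives $x_1,\dots,x_{n-1}$ and a distribution on $\operatorname{supp}P'$ with mean $(\mu(P)+\sum_{j<n}x_je_j,\ \beta)$. Its states with bit $1$ have total mass $\beta$.

Move each state $(y,0)$ to one of the points $y\pm3e_n$ that lies in $\operatorname{supp}P$. This shifts the mean by $ae_n$, where $|a|\le3(1-\beta)\le7/4$. For a state $(y,1)$ both points lie in $\operatorname{supp}P$. Dividing this mass between them, we can add any further shift $te_n$ with $|t|\le5/4$.

Since $|a-m_n|\le9/4$, one of the numbers $m_n\pm1$ is within $5/4$ of $a$. Take it as $x_n$. ∎

**Proposition 4.** There is an absolute $c>0$ with the following property. Let $\mathcal A$ be a random finite family of nonzero vectors in $\mathbb R^n$, with finitely many outcomes. Let $K$ be a convex set that, for every outcome, contains
$$\{x:|\langle a,x\rangle|\le2\text{ for all }a\in\mathcal A\}.$$
Let $Q$ be a strictly lower triangular matrix. Suppose that for every $j$,
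$$\sum_iQ_{ij}^2\le c,\qquad \mathbb E\sum_{a\in\mathcal A}a_j^2\,e^{-c/|a|^2}\le c.\tag{1}$$
Then some $x\in K$ satisfies $x+Qx\in\{\pm1\}^n$.

*Proof.* Add to each outcome the nonzero rows of $4Q$ and the vectors $\sqrt c\,e_j$. Put
$$\chi(y)=\big(1-(2|y|-1)_+^3\big)_+^4,\qquad U=-\log\chi.$$
The function $\chi$ is even, log-concave and $C^2$. It equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $(-1,1)$. The function $U''\chi=(\chi')^2/\chi-\chi''$ is bounded.

For a fixed outcome, and $\sigma=100$, consider the compactly supported even density
$$F(x)\propto e^{-|x|^2/2\sigma^2}\prod_a\chi(\langle a,x\rangle).$$
Since $\int\partial_j^2F=0$,
$$I_j:=\int\frac{(\partial_jF)^2}{F}=\sigma^{-2}+\sum_aa_j^2\,\mathbb E_F\,U''(\langle a,x\rangle).$$

Under $F$, the variable $\langle a,x\rangle$ has density proportional to $\chi\rho$, where $\rho(y)=e^{-y^2/(2\sigma^2|a|^2)}\nu(y)$. By Prékopa's theorem $\nu$ is log-concave. It is also even, so it is nonincreasing in $|y|$. Thus $\int U''\chi\rho\le C\rho(1/2)$ and $\int\chi\rho\ge\rho(1/4)/2$. It follows that
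$$\mathbb E_F\,U''(\langle a,x\rangle)\le2C\exp\Big(-\frac{3}{32\sigma^2|a|^2}\Big).$$
For small $c$, averaging over outcomes and using (1) gives
$$\mathbb EI_j\le10^{-4}+36Cc\le1/324.$$

We have $\Delta(F,6e_j)\le3\int|\partial_jF|\le3\sqrt{I_j}$. So the mixture of the densities $F$ has all these shift distances at most $1/6$.

Round the mixture to a grid $M^{-1}\mathbb Z^n$, with $M$ an integer. This keeps the mean zero and does not increase the shift distances. For large $M$, the support lies in the convex set $K\cap\{x:\|Qx\|_\infty\le1/2\}$.

Apply Lemma 3 with $m_j$ equal to $-(Qx)_j$ clipped to $[-\frac12,\frac12]$. The resulting $x$ lies in this convex set, so no clipping took place. ∎

## 3. Proof of Theorem 1

In this section $\|t\|$ is the distance from $t$ to $\mathbb Z$, and $e(t)=e^{2\pi it}$. For a power series, $\|\cdot\|_2$ is the $\ell_2$ norm of its coefficients.

### Part (a)

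By compactness it suffices to colour $[N]$. Since $h\ge1$, only differences $d\le N$ matter. Let $\ell_d$ be the power of two in $(h(d)^2/2,\ h(d)^2]$. For small $c_0$ we have $\ell_d\ge2$.

**The filter.** Put
$$w(\theta)=\min\Big\{1,\ \min_{d\le N}\ell_d\|d\theta\|\Big\}.$$
Then
$$\eta:=-\int_0^1\log w\ \le\ \sum_d\int_0^1\log_+\frac1{\ell_d\|d\theta\|}\,d\theta\ =\ \sum_d\frac2{\ell_d}\ \le\ 4c_0.$$

Let $H(z)=\sum_{k\ge0}H_kz^k$ be the outer function on the unit disc with boundary modulus $e^\eta w$ and $H(0)>0$. Its coefficients are real because $w$ is even. Also $H_0=\exp\int\log(e^\eta w)=1$. Hence
$$|H|\le2,\qquad\sum_{k\ge1}H_k^2\le e^{2\eta}-1\le c.\tag2$$

For $0<r<1$ we have $|1-re(d\theta)|\ge\frac12|1-e(d\theta)|\ge2\|d\theta\|$. On the unit circle, therefore,
$$\Big|\frac{H(z)}{1-rz^d}\Big|\le\min\{\ell_d,\ \|d\theta\|^{-1}\}.$$
The square of the right side has integral at most $4\ell_d$. Letting $r\to1$ and applying Fatou's lemma to the coefficients gives
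$$\|H/(1-z^d)\|_2^2\le4\ell_d.\tag3$$

For $x\in\mathbb R^N$ define
$$f(n)=\sum_{j\le n}H_{n-j}x_j,\qquad S_d(n)=f(n)+f(n-d)+f(n-2d)+\cdots,$$
both being zero for $n\le0$. Thus $f=x+Qx$, where $Q$ is strictly lower triangular. By (2), $Q$ satisfies the first condition in (1).

Let $K$ be the convex set of $x$ such that $|S_d(n)|\le h(d)/2$ for all $d,n\le N$. A sum along a progression is a difference of two values of $S_d$. So it suffices to find $x\in K$ with $f\in\{\pm1\}^N$.

**The constraints.** Put $\ell_{d,i}=2^{-i}\ell_d$ for $0\le i\le\log_2\ell_d$, and
$$F_{d,0}=\frac H{1-z^d},\qquad F_{d,i}=H\cdot\big(1+z^d+\dots+z^{(\ell_{d,i}-1)d}\big)\quad(i\ge1).$$
By (2) and (3), $\|F_{d,i}\|_2^2\le4\ell_{d,i}$ for all $i$. The convolution $(F_{d,i}*x)(n)$ equals $S_d(n)$ when $i=0$. It equals $S_d(n)-S_d(n-\ell_{d,i}d)$ when $i\ge1$.

For $n\in[N]$, define the vector $a_{d,i,n}$ by
$$\langle a_{d,i,n},x\rangle=\frac{8(i+1)^2}{h(d)}\,(F_{d,i}*x)(n).$$
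Choose $u$ uniformly modulo $\max_{d\le N}\ell_d$. Put $a_{d,i,n}$ in $\mathcal A$ when $\ell_{d,i}$ divides $\lfloor n/d\rfloor+u$. This has probability $1/\ell_{d,i}$.

Suppose $|\langle a,x\rangle|\le2$ for all $a\in\mathcal A$, and fix $d$ and $n$. If the largest power of two dividing $\lfloor n/d\rfloor+u$ is $\ell_{d,i}<\ell_d$, replace $n$ by $n-\ell_{d,i}d$. Repeat until $n\le0$ or $\ell_d$ divides $\lfloor n/d\rfloor+u$. Each $i$ is used at most once, so
$$|S_d(n)|\le\sum_{i\ge0}\frac{h(d)}{4(i+1)^2}\le\frac{h(d)}2.$$
Thus $x\in K$, as Proposition 4 requires.

Next,
$$|a_{d,i,n}|^2\le256(i+1)^42^{-i},\qquad\frac1{\ell_{d,i}}\sum_n(a_{d,i,n})_j^2\le\frac{256(i+1)^4}{h(d)^2}.$$
So the second sum in (1) is at most
$$\sum_d\frac1{h(d)^2}\sum_{i\ge0}256(i+1)^4\exp\Big(-\frac{c\,2^i}{256(i+1)^4}\Big).$$
The inner series converges. For small $c_0$ the total is at most $c/2$, and Proposition 4 gives a balanced colouring.

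**Counting.** Suppose $Z_N(h)\le e^{cN/64}$. For each balanced colouring $f'$, add the vector $4(I+Q)^{\mathsf T}f'/N$ to $\mathcal A$, and add the condition $|\langle f',f\rangle|\le N/2$ to $K$.

Since $\|I+Q\|_{\rm op}\le2$, each new vector has squared length at most $64/N$. Together they add at most $64/N$ to the second sum in (1). For large $N$, Proposition 4 therefore gives a balanced colouring different from every $f'$. This is a contradiction.

### Part (b)

We may assume $h\ge1$, since otherwise $Z_N(h)=0$. Put $\psi_d=h(d)^{-2}$ and $\Psi=\sum_{d\le D}\psi_d$, and fix $0<\delta<1/8$.

The sequence $\psi_d$ is nonincreasing and has divergent sum. Schmidt's quantitative Khinchin theorem [Sc] then states that, for almost every $\theta$,
$$\#\{d\le D:\|d\theta\|<\delta\psi_d\}\sim2\delta\Psi\qquad(D\to\infty).$$
Fix $D$ such that the set $\Omega$ on which this count is at least $\delta\Psi$ has measure at least $1-\delta$.

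Let $L_d=\lfloor1/(4\delta\psi_d)\rfloor\ge1/(8\delta\psi_d)$ and $D_d(\theta)=\sum_{0\le j<L_d}e(jd\theta)$. If $\|d\theta\|<\delta\psi_d$, then $|D_d(\theta)|^2\ge L_d^2/2$. Hence
$$\sum_{d\le D}\psi_d^2|D_d|^2\ge\frac\Psi{128\delta}\quad\text{on }\Omega.$$

Let $f$ be balanced on $[N]$, and put $\hat f(\theta)=\sum_nf(n)e(n\theta)$. Every coefficient of $\hat fD_d$ is a sum along a progression of difference $d$. So for large $N$,
$$\int|\hat f|^2\sum_{d\le D}\psi_d^2|D_d|^2\le\sum_{d\le D}\psi_d(N+dL_d)\le2N\Psi.$$
Therefore $\int_\Omega|\hat f|^2\le256\delta N$.

The quadratic form $\int_{\Omega^c}|\hat f|^2$ on $\mathbb R^N$ has eigenvalues in $[0,1]$ and trace at most $\delta N$. Its eigenvectors with eigenvalue above $1/2$ span a space of dimension at most $2\delta N$. Every balanced $f$ is within distance $\sqrt{512\delta N}$ of that space.

The ball of radius $\sqrt N$ in that space has a $\sqrt{\delta N}$-net of size at most $(3/\sqrt\delta)^{2\delta N}$. Every balanced $f$ differs from the sign pattern of some net point in $O(\delta N)$ places. Hence $Z_N(h)\le\exp(O(\delta\log\frac1\delta)N)$ for large $N$. Now let $\delta\to0$. ∎

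## 4. Proof of Theorem 2

From now on $d$ is the dimension and $2<p\le\infty$. We write $\|\cdot\|$ for the $\ell_p$ norm and $|\cdot|$ for the Euclidean norm. Constants $C$ depend only on $p$. We may assume that $d$ is large in terms of $p$.

The lower bound is standard. Take a Hadamard matrix of order $k\in(d/2,d]$ and delete its constant column. Its rows sum to zero, and any $k/2$ of them have a sum of Euclidean length $k/2$. Normalizing gives $S_p(d)\ge\sqrt k/2$.

For the upper bound we use four known results.

- **[GS]** A zero-sum family in the unit ball of a $k$-dimensional normed space can be ordered with all partial sums of norm at most $k$.
- **[OA, Theorem 1.1]** Every finite sequence in the Euclidean unit ball of $\mathbb R^m$ has a signing with all partial sums of length $O(\sqrt m)$.
- **[Ba]** Let $K$ be a symmetric convex body of standard Gaussian measure at least $1-1/(2n)$. Every sequence of $n$ vectors of length at most $1/5$ has a signing with all partial sums in $K$.
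- **Chobanyan's transference** (see [BN, §1.4]). If every ordering of a zero-sum family has a signing with all partial sums in a symmetric convex body $K$, then some ordering has all unsigned partial sums in $K$.

A *schedule* for a finite family $V$ assigns distinct times $\tau_v\in(0,1)$ to its members. Its *error* is
$$e(t)=\sum_{v\in V}(\mathbf 1[\tau_v\le t]-t)\,v.$$
We will partition the given family into $O(1)$ parts and schedule each part with small error. Ordering all vectors by time then proves the theorem. Indeed, errors add, the total sum is zero, and each tie involves $O(1)$ vectors.

The *centred partial sums* of $v_1,\dots,v_g$ are $\sum_{j\le i}v_j-\frac ig\sum_{j\le g}v_j$.

### 4.1 Safe errors

Define a convex potential by
$$\Phi(y)=1+\|\lambda y\|^p,\quad\lambda=d^{-1/2}\qquad(p<\infty),$$
$$\Phi(y)=\sum_i\cosh(\lambda y_i),\quad\lambda=\kappa\sqrt{(\log d)/d}\qquad(p=\infty).$$
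Here $\kappa>0$ is a small absolute constant. Call $\zeta$ *$m$-safe at $y_0$* if
$$\Phi(y+4\zeta)\le e^{C_1\lambda^2m}\,\Phi(y)\quad\text{whenever }\|y-y_0\|\le2,$$
where $C_1$ is a sufficiently large constant. The safe vectors form a convex set containing $0$.

Fix $y_0$ and let
$$R(w)=\frac{\Phi(y_0+w)-\Phi(y_0)-\langle\nabla\Phi(y_0),w\rangle}{\Phi(y_0)}.$$
Define $\|w\|_\circ^2=\sum_iq_iw_i^2$, where
$$q_i=\Big(\frac{|\lambda y_{0,i}|^p}{2\Phi(y_0)}+\frac1{2d}\Big)^{1-2/p}\quad(p<\infty),\qquad q_i=\frac{\cosh(\lambda y_{0,i})}{\Phi(y_0)}\quad(p=\infty).$$
Hölder's inequality gives $\|w\|_\circ\le\|w\|$. Taylor's theorem gives
$$R(w)\le C\big(\lambda^2\|w\|_\circ^2+\lambda^p\|w\|^p\big)\quad(p<\infty),\qquad R(w)\le\sum_iq_i(\lambda w_i)^2e^{\lambda|w_i|}\quad(p=\infty).\tag4$$
In particular $R(w)\le C\lambda^2$ when $\|w\|\le8$.

For $m\ge1$, a vector $\zeta$ is $m$-safe at $y_0$ provided that
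$$\langle\nabla\Phi(y_0),\zeta\rangle\le0\quad\text{and}\quad R(8\zeta)\le C\lambda^2m\,e^{C\lambda^2m}.\tag5$$
To see this, note that $\Phi(y_0)\le C\Phi(y)$, and that convexity gives
$$\Phi(y+4\zeta)\le\Phi(y)+\tfrac12\Phi(y_0)\big(R(2(y-y_0))+R(8\zeta)\big).$$
Consequently, if $\|v\|\le1$, then one of $\pm v$ is $1$-safe at $y_0$.

**Lemma 5.** Let $V$ be a finite family in the unit ball, and let $y_0\in\mathbb R^d$. Let $\pi$ be a linear map from $\mathbb R^d$ onto a space $E$ of dimension $m\ge1$ that is spanned by $\pi(V)$. There is a linear map $T$ with $\pi T=\pi$ and the following properties.

1. For $v\in V$, the vector $Tv$ is a linear combination of members of $V$ whose coefficients have total absolute value at most $5\sqrt m$.
2. If $x\in[0,1]^V$ has at most $d$ fractional coordinates, they can be rounded to give $b\in\{0,1\}^V$ such that $T\sum_v(b_v-x_v)v$ is $m$-safe at $y_0$.
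3. Any subfamily of at most $d^{11}$ vectors can be ordered so that $Tz$ is $m$-safe at $y_0$ for every centred partial sum $z$.

*Proof.* **A lifting.** Given $v_1,\dots,v_r\in V$ whose images span $E$, define a Euclidean norm on $E$ by
$$|z|_E^2=\min\Big\{|\alpha|^2+\Big\|\sum_a\alpha_av_a\Big\|_\circ^2:\ \pi\sum_a\alpha_av_a=z\Big\}.$$
Let $M$ be the matrix of this quadratic form. Every listed vector has $|\pi v_a|_E^2\le2$.

Start with $m$ vectors whose images have the largest absolute determinant $\Delta$. Hadamard's inequality gives $\det M\le2^m\Delta^{-2}$. While some $v\in V$ has $|\pi v|_E^2>8$, add it to the list. Each addition decreases $M$ and divides $\det M$ by at least $4$.

On the other hand, $M\succeq(\sum_a\pi v_a(\pi v_a)^{\mathsf T})^{-1}$. The Cauchy–Binet formula therefore gives $\det M\ge2^{-r}\Delta^{-2}$. So the process stops with $r\le3m$.

Let $Lz=\sum_a\alpha_av_a$ for the minimizing $\alpha$. The map $L$ is linear, and $T=L\pi$ satisfies property 1. With $s_i=(\sum_av_{a,i}^2)^{1/2}$ we have
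$$\|Lz\|_\circ\le|z|_E,\qquad|(Lz)_i|\le s_i|z|_E,\qquad\|s\|\le\sqrt{3m}.\tag6$$

**A body of errors.** We find a symmetric convex body $K\subset E$ with two properties.

- Every sequence of at most $d^{11}$ vectors with $|\cdot|_E\le3$ has a signing with all partial sums in $15K$.
- For $z\in K$ we have $R(480Lz)\le C\lambda^2me^{C\lambda^2m}$.

If $m\le\log^2d$, take a ball of radius $C\sqrt m$. The first property follows from [OA]. By (6), points of $K$ have $\|Lz\|_\circ\le C\sqrt m$ and $\|Lz\|\le Cm$. The second property then follows from (4), since $d$ is large.

Suppose $m>\log^2d$. Let $K$ consist of those $z$ with $|z|_E\le2\sqrt m$ for which the right side of (4), at $w=480Lz$, is at most $C\lambda^2me^{C\lambda^2m}$. By [Ba], it suffices to show that a standard Gaussian vector $g$ in $E$ lies in $K$ with probability at least $1-d^{-12}$. Each estimate below fails with probability at most $d^{-13}$, as does $|g|_E\le2\sqrt m$.

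*Case $p<\infty$.* By (6), $\mathbb E\|Lg\|\le C\sqrt m$. Since $q_i\ge(2d)^{2/p-1}$, the function $\|Lg\|$ has Lipschitz constant at most $C\min\{\sqrt m,d^{1/2-1/p}\}$. Gaussian concentration gives
$$\lambda^p\|Lg\|^p\le C\Big(\frac md\Big)^{p/2}+C\,\frac md\,(\log d)^{p/2}d^{-(1-2/p)}\le C\lambda^2m.$$
Also $\|Lg\|_\circ^2\le4m$. This bounds the right side of (4).

*Case $p=\infty$.* Each $X_i=480\lambda(Lg)_i$ is Gaussian with variance at most $C\lambda^2m$. Hence $\mathbb EX_i^2e^{|X_i|}\le C\lambda^2me^{C\lambda^2m}$, and $\max_i|X_i|\le U:=C\lambda\sqrt{m\log d}$.

Put $Y_i=\min\{|X_i|,U\}$. By (6), the function $(\sum_iq_iY_i^2e^{Y_i})^{1/2}$ of $g$ is $C\lambda e^U$-Lipschitz. Gaussian concentration gives
$$\sum_iq_iX_i^2e^{|X_i|}\le C\lambda^2me^{C\lambda^2m}+C\lambda^2e^{2U}\log d.$$
If $m\le\sqrt d$, then $U\le1$. For all $m\le d$, a small $\kappa$ ensures $e^{2U}\le d^{1/4}$. In both ranges $e^{2U}\log d\le Cm$, as needed.

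**Rounding and ordering.** By (5), $Tz$ is $m$-safe whenever $\pi z\in60K$ and $\ell(z):=\langle\nabla\Phi(y_0),Tz\rangle\le0$.

For property 2, first let $x$ be dyadic and round one binary digit at a time, as in [LSV]. The error at digit $k$ is $2^{-k}$ times a signed sum. We can choose that sum with image in $15K$. Reversing all its signs if necessary makes $\ell$ nonpositive on it. Summing over $k$ proves the claim, and general $x$ follows by a limit.

For property 3, apply Chobanyan's transference to the vectors $\pi(v-\bar v)/2$, where $\bar v$ is the mean of the subfamily. This puts the images of all centred partial sums in $30K$. Rotate the order cyclically so that it starts where $\ell$ of the centred partial sum is largest. The new centred partial sums are differences of old ones. They have images in $60K$ and satisfy $\ell\le0$. ∎

### 4.2 Layers and stages

Put $\varepsilon=d^{-100}$. We extract layers by outlier removal, as in [DV]. Suppose $n'$ vectors remain. Start with $V$ equal to all of them, and let
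$$A=\varepsilon^2I+\frac1{n'}\sum_{v\in V}vv^{\mathsf T}.$$
While some $v\in V$ has $v^{\mathsf T}A^{-1}v>d^2$, delete it from $V$ and update $A$.

Each deletion multiplies $\det A$ by at most $e^{-d^2/n'}$. The eigenvalues of $A$ stay in $[\varepsilon^2,2d]$, so at most $n'/(2\sqrt d)$ vectors are deleted. The final $V$ is a *layer*. Repeat with the deleted vectors.

For a layer, put $u_v=A^{-1/2}v$. Let $W$ be the span of the eigenvectors of $A$ with eigenvalue at least $2\varepsilon^2$, and let $\Pi$ be the orthogonal projection onto $W$. Then
$$|u_v|\le d,\qquad|(I-\Pi)v|\le2\varepsilon d.$$

For a subfamily $G$, let $\Gamma_G$ be the average of $u_vu_v^{\mathsf T}$ over $G$. Call $G$ *$\gamma$-spanning* if $\Pi\Gamma_G\Pi\succeq\gamma\Pi$. We have $\Gamma_V=\frac{n'}{|V|}(I-\varepsilon^2A^{-1})$. So the layer is $\frac12$-spanning, and $\Gamma_V$ commutes with $\Pi$.

Successive layers shrink by a factor of at least $\sqrt d$. Divide them into $2000$ parts according to their index modulo $2000$. **From now on we schedule one part.** In it, successive layer sizes differ by a factor of at least $d^{1000}$.

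Go through its layers from largest to smallest, and declare some of them *active* as follows. For the current layer let
$$B=\varepsilon^2I+\varepsilon^{-2}\sum\Pi',\qquad\|w\|_*^2=w^{\mathsf T}B^{-1}w,$$
where the sum runs over the projections of the larger active layers. Let $E\subseteq W$ be spanned by the eigenvectors of $\Pi B^{-1}\Pi$ with eigenvalue above $1$. Let $\pi$ be the orthogonal projection onto $E$, and let $m=\dim E$. The layer is active if $m\ge1$. Note that $\pi(V)$ spans $E$.

For $v$ in the layer,
$$\|v-\pi v\|_*\le|v|+\varepsilon^{-1}|(I-\Pi)v|\le3d.\tag7$$
For every $w$, expanding $\|w\|_*^2=(B^{-1}w)^{\mathsf T}B(B^{-1}w)$ gives
$$|\varepsilon^2B^{-1}w|\le\varepsilon\|w\|_*,\qquad|\varepsilon^{-2}\Pi'B^{-1}w|\le\varepsilon^{-1}\|w\|_*.\tag8$$

An active layer multiplies $\det B$ by at least $\varepsilon^{-2m}$. If $\bar m$ is the sum of all the dimensions $m$, it follows that $\varepsilon^{-2\bar m}\le((\bar m+1)\varepsilon^{-4})^d$. Hence $\bar m\le3d$.

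A *stage* is an active layer, or the union of a maximal run of inactive layers. The layers in such a run have the same $B$. Number the stages $1,\dots,J$ from smallest to largest, with sizes $n_j$. Then
$$J\le6d+1,\qquad\sum_jm_j\le3d,\qquad n_{j+1}\ge d^{999}n_j.\tag9$$

### 4.3 Cutting a layer

**Lemma 6.** Let $G$ be a $\gamma$-spanning subfamily of a layer, with $g$ members and $\gamma\ge1/16$. Let $\psi:[0,1]\to W$ vanish at $0$ and $1$. Assume that $G$ is the whole layer or that $\psi=0$. Let $N\ge d^{10}(1+\sup|\psi|)$ be an integer.

Then there are times $0=t_0<\dots<t_k=1$ and points $x^0=\mathbf 0,\dots,x^k=\mathbf 1$ of $[0,1]^G$, each with at most $d$ fractional coordinates, such that the following hold.

1. For every $a$, $\ \big|\sum_v(x_v^a-t_a)v-A^{1/2}\psi(t_a)\big|\le2\varepsilon d^6$.
2. However the fractional coordinates are rounded, the resulting sets are nested. Their successive differences $G_a$ are $\gamma/8$-spanning and satisfy
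$$1\le|G_a|\le4N,\qquad\frac{|G_a|}{4g}\le t_a-t_{a-1}\le\frac{4N}g.$$

*Proof.* If $g<3N$, take $k=1$. Otherwise apply [GS] to the pairs $(u_v,u_vu_v^{\mathsf T})$ minus their mean, in the norm $\max\{|u|/d,\ \|M\|_{\rm op}/d^2\}$. In the resulting order, the centred partial sums of the two components have norms at most $4d^3$ and $4d^4$.

Cut this order into $2k-1$ consecutive blocks. All have size $N$, except the last, whose size is in $[N,3N)$. For $0<a<k$, put $t_a=(2a-\frac12)N/g$. Let $x_v^a$ be $1$ before block $2a$ and $0$ after it. Inside that block put $x_v^a=\frac12+\langle u_v,\xi\rangle$, with $\xi\in W$ to be chosen. Then
$$\sum_v(x_v^a-t_a)u_v=r+M\xi,$$
where $M$ is the sum of $u_vu_v^{\mathsf T}$ over the block, and
$$|r|\le4d^3,\qquad\|M-N\Gamma_G\|_{\rm op}\le8d^4.$$

Since $\Pi M\Pi\succeq\frac12\gamma N\Pi$, we can solve $\Pi(r+M\xi)=\psi(t_a)$ with
$$|\xi|\le\frac{32(|\psi(t_a)|+4d^3)}N\le\frac1{2d}.$$
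Thus $x^a\in[0,1]^G$.

If $G$ is the whole layer, then $(I-\Pi)\Gamma_G\xi=0$. If $\psi=0$, then $|M\xi|\le128d^5$. In either case $|(I-\Pi)(r+M\xi)|\le d^6$. Applying $A^{1/2}$ gives property 1.

Within the block, pass to an extreme point among the solutions with the same value of $\sum_vx_v^av$. This leaves at most $d$ fractional coordinates.

Finally, $G_a$ contains block $2a-1$ and is contained in that block and its neighbours. The second-moment estimate for block $2a-1$ gives property 2. ∎

### 4.4 Building the schedule

We schedule the stages in increasing order. The error $e_j$ of stage $j$ will have three main parts: a correction $\varphi_j$ requested by earlier stages, a safe part $\zeta_j$, and a part $w_j$ that later stages will cancel. Define
$$y_k=\sum_{j<k}\zeta_j,\qquad\varphi_k=-\varepsilon^{-2}\Pi_k\sum_{j<k}B_j^{-1}w_j\quad(k\text{ active}),$$
and $\varphi_k=0$ for inactive $k$. We maintain the following for all $t\in[0,1]$.

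- **(A)** $\|e_j-\varphi_j-\zeta_j-w_j\|\le d^{-2}$.
- **(B)** The function $w_j$ vanishes at $0$ and $1$ and is $d^{20}n_j$-Lipschitz in the Euclidean norm. Also $\|w_j\|_*\le d^{20}$, in the norm of stage $j$.
- **(C)** The function $\zeta_j$ is $d^{20}n_j$-Lipschitz apart from jumps of $\ell_p$ norm at most $1$ at the times of stage $j$. All times used in stages $1,\dots,j$ are at least $1/(d^5n_j)$ apart.
- **(D)** $\Phi(y_j+\zeta_j)\le e^{C_1\lambda^2(m_j+1)}\Phi(y_j)$.

**These properties imply the theorem.** By the definition of $B_j$,
$$\sum_j(w_j+\varphi_j)=\sum_j\varepsilon^2B_j^{-1}w_j.$$
By (8), (9) and (B), this has norm at most $1$. So (A) gives $\|\sum_je_j\|\le\|y_{J+1}\|+2$.

By (D) and (9), $\Phi(y_{J+1})\le e^{C\lambda^2d}\Phi(0)$. Hence $\|y_{J+1}\|\le C\sqrt d$ for $p<\infty$, and $\|y_{J+1}\|\le C\sqrt{d\log d}$ for $p=\infty$.

It remains to construct stage $k$. Write $n=n_k$ and $N_1=d^{240}$. The properties of the earlier stages, with (8) and (9), give three facts.

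- $|\varphi_k|\le d^{122}$.
- $\varphi_k$ is $d^{-500}n$-Lipschitz.
- On any interval of length at most $8N_1/n$, the function $y_k$ has at most one jump and varies by at most $2$.

**An active stage.** We subdivide three times.

1. Apply Lemma 6 to the layer, with $\psi=A^{-1/2}\varphi_k$ and $N=N_1$. This is allowed because $|\psi|\le d^{222}$. Round each interior cut by Lemma 5(2), taking $y_0$ to be the value of $y_k$ at the time of the cut. Assign each resulting group to its time interval.
2. Apply Lemma 6 to each group, with $\psi=0$ and $N=d^{10}$, rescaling time to the group's interval. Round the cuts in the same way.
3. Order each resulting subgroup by Lemma 5(3), taking $y_0$ to be the value of $y_k$ at the start of its interval. Divide that interval into equal *slots*, one for each vector, in this order.

By Lemma 6(2), every slot has length between $1/(16n)$ and $4N_1/n$.

Each division point created in step $i$ carries a vector $z$, which is a rounding error or a centred partial sum. It also carries the map $T$ used there. Let $\zeta^i$ and $w^i$ be the piecewise linear interpolations of the values $Tz$ and $z-Tz$. Both are set to zero at the ends of the interval being subdivided.

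Each $z$ is a linear combination of vectors of the layer, with coefficients of total absolute value at most $d^{11}$. Since $\pi(z-Tz)=0$, Lemma 5(1) and (7) give
$$|z|,\quad|Tz|,\quad\|z-Tz\|_*\ \le\ d^{14}.$$
Thus $w_k=w^1+w^2+w^3$ satisfies (B).

Suppose a group $G$ occupies an interval, and let $\theta\in[0,1]$ be the relative position of $t$ in it. Then the schedule's error is the linear interpolation of its two endpoint values, plus $\sum_{v\in G}(\mathbf 1[\tau_v\le t]-\theta)v$.

Apply this identity at the three levels of subdivision, and use Lemma 6(1) and the Lipschitz bound on $\varphi_k$. On the slot of a vector $v$, with $\theta$ now the relative position in the slot, we obtain
$$\Big\|e_k-\varphi_k-w_k-\zeta^1-\zeta^2-\zeta^3-(\mathbf 1[\tau_v\le t]-\theta)v\Big\|\le d^{-3}.\tag{10}$$

**An inactive stage.** Here (7) gives $\|v\|_*\le3d$ for every vector. By [GS], there is an order whose centred partial sums satisfy $\|\cdot\|_*\le6d^2$. Use $n$ equal slots, and let $w_k$ interpolate these sums. Put $\zeta^1=\zeta^2=\zeta^3=0$. Then (B) and (10) hold.

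**Choosing the times.** Let $\delta=d^{-3}$ and consider the slot of a vector $v$. One of $\pm v$ is $1$-safe at the value of $y_k$ at the start of the slot.

- If $v$ is safe, place $\tau_v$ at relative position $\delta$ or $3\delta$. On the slot put $\zeta^4=\mathbf 1[\tau_v\le t](1-\theta)v$.
- Otherwise place $\tau_v$ at relative position $1-\delta$ or $1-3\delta$. On the slot put $\zeta^4=-\mathbf 1[t<\tau_v]\,\theta v$.

In both cases $\zeta^4$ is $1$-safe at that point. It differs from $(\mathbf 1[\tau_v\le t]-\theta)v$ by at most $3\delta$ in norm.

The slot contains at most one time from an earlier stage. So one of the two permitted positions is at distance at least $\delta/(16n)$ from all earlier times, and we choose that position. It is also at least this far from the ends of the slot.

Put $\zeta_k=\zeta^1+\zeta^2+\zeta^3+\zeta^4$. Then (C) holds, and (A) follows from (10).

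Finally, each $\zeta^i(t)$ is a convex combination of vectors that are $(m_k+1)$-safe at points within distance $2$ of $y_k(t)$. By convexity,
$$\Phi(y_k+\zeta_k)\le\frac14\sum_{i=1}^4\Phi(y_k+4\zeta^i)\le e^{C_1\lambda^2(m_k+1)}\Phi(y_k).$$
This is (D). The induction is complete, and Theorem 2 follows. ∎

## References

- **[AS]** E. Akbas and S. Sra, *Boolean small-ball inequalities for discrepancy theory*, arXiv:2609.20785.
- **[Ba]** W. Banaszczyk, *On series of signed vectors and their rearrangements*, Random Structures Algorithms 40 (2012).
- **[BN]** N. Bansal and A. Nikolov, *Discrepancy Theory: An Algorithmic and Geometric Perspective*, arXiv:2608.00140.
- **[Be]** J. Beck, *A discrepancy problem: balancing infinite dimensional vectors*, in Number Theory – Diophantine Problems, Uniform Distribution and Applications, Springer, 2017.
- **[BS]** J. Beck and J. Spencer, *Well-distributed 2-colorings of integers relative to long arithmetic progressions*, Acta Arith. 43 (1984).
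- **[DV]** J. Dunagan and S. Vempala, *Optimal outlier removal in high-dimensional spaces*, J. Comput. System Sci. 68 (2004).
- **[Er]** P. Erdős, *Remarks on number theory V*, Mat. Lapok 17 (1966).
- **[GFL]** S. Guo, E. X. Fang and J. Lu, *Vector balancing via directional total variation*, arXiv:2609.11189.
- **[GS]** V. S. Grinberg and S. V. Sevast'yanov, *Value of the Steinitz constant*, Funct. Anal. Appl. 14 (1980).
- **[KL]** S. R. Karingula and S. Lovett, *An elementary proof of the Komlós conjecture*, arXiv:2609.20979.
- **[LM]** S. Lovett and R. Meka, *Constructive discrepancy minimization by walking on the edges*, SIAM J. Comput. 44 (2015).
- **[LSV]** L. Lovász, J. Spencer and K. Vesztergombi, *Discrepancy of set-systems and matrices*, European J. Combin. 7 (1986).
- **[MS]** J. Matoušek and J. Spencer, *Discrepancy in arithmetic progressions*, J. Amer. Math. Soc. 9 (1996).
- **[OA]** OpenAI, *The Euclidean Steinitz–Bergström theorem*, preprint, September 2026, github.com/openai/math.
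- **[Ro]** K. F. Roth, *Remark concerning integer sequences*, Acta Arith. 9 (1964).
- **[Sc]** W. M. Schmidt, *A metrical theorem in Diophantine approximation*, Canad. J. Math. 12 (1960).
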